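\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{linconj}{Linearization Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hur}{\mathfrak{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vv}{\mathbf{v}}
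\newcommand{\MUR}{MU\mathbb{R}}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Quaternion Group Acts Nonlinearly on Lubin--Tate Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group $Q_8$ acts on the $2$-primary Lubin--Tate spectrum of height $4k+2$. We show that its fixed locus in Lubin--Tate space has exactly $k+1$ irreducible components, each of dimension $k$. The linearization conjecture for finite subgroups of the Morava stabilizer group is therefore false at every height $4k+2\geq 6$. At height $6$ it even predicts the wrong group cohomology. We also show that $N_{C_2}^{Q_8}\MUR$ does not satisfy the Gap Theorem.
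\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chromatic homotopy theory assembles the sphere spectrum from its $K(h)$-localizations, and it presents each of these as the homotopy fixed points of the Morava stabilizer group acting on a Lubin--Tate spectrum $E_h$ \cite{DH2}. In practice one begins with a finite group $G$ of automorphisms of the height $h$ formal group, and with the spectral sequence
\[
  H^*(G;\pi_*E_h)\Rightarrow \pi_*E_h^{hG}.
\]
The first obstacle is to describe $\pi_*E_h$ as a $G$-module. After divided powers are adjoined, the action is induced from the linear action on the Dieudonn\'e module $M$ \cite{DH1,HG}. For a finite group, it has been expected that no denominators are needed.

\begin{linconj}
For every finite subgroup $G$ of the Morava stabilizer group, $\pi_*E_h$ is equivariantly isomorphic to a completion of $\Sym(M)[\Delta^{-1}]$, where $\Delta$ is the norm of a linear form.
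\end{linconj}

This is usually called Hopkins' conjecture, and it is also credited to Hill--Hopkins--Ravenel and to Ray; see the introduction of \cite{BR}. It circulates in several forms. They differ in the choice and grading of the representation, and in whether the isomorphism is one of rings or only of modules. For cyclic $2$-groups, a linear presentation was found by Hill--Hopkins--Ravenel in unpublished work and established by Beaudry--Hill--Shi--Zeng \cite{BHSZ}, using norms of Real bordism. For height $p-1$ at odd primes, see \cite{Ray}.

At the prime $2$, the only noncyclic finite $2$-subgroup is $Q_8$, which occurs at the heights $4k+2$ \cite{Hewett}. At height $2$ it acts linearly, as one sees from elliptic curves \cite{Beaudry}. To reach the other heights, one would like to imitate the cyclic theory with the spectrum $N_{C_2}^{Q_8}\MUR$. Guillou, Keyes, and Mehrle began this program by computing its zero slice \cite{GKM}.

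We prove that the expected linear presentation does not exist. Call an action \emph{linearizable} if it has a presentation as above modulo $2$ and in degree zero, for some graded representation (Definition~\ref{def:linear}). Every ring-theoretic form of the conjecture implies this.

\begin{maintheorem}[Theorem~\ref{thm:nonlinear}]\label{main:nonlinear}
The action of $Q_8$ on $\pi_*E_{4k+2}$ is not linearizable for any $k\geq1$. Consequently, a finite $2$-subgroup of the $2$-primary Morava stabilizer group acts linearizably if and only if it is cyclic or the height is $2$.
\end{maintheorem}

The fixed points of a linear action form a linear subspace, so we look at the fixed points of $Q_8$ on Lubin--Tate space. These are the deformations that carry an action of the order $\Lambda=\Z_2\{1,i,j,ij\}$. For a cyclic group the corresponding order is maximal. Here $\Lambda$ has index two in the maximal order $\Hur$ of Hurwitz quaternions, and this breaks the fixed locus into pieces.

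\begin{maintheorem}[Theorem~\ref{thm:components} and Corollary~\ref{cor:zeroslice}]\label{main:components}
The fixed locus of $Q_8$ on $\Spec\pi_0E_{4k+2}$ has exactly $k+1$ irreducible components $F_0,\dots,F_k$. Each is the image of an explicit finite map from a smooth $k$-dimensional disc. At the generic point of $F_b$, the formal group has height $2$ and the \'etale Tate module is $\Lambda^b\oplus\Hur^{k-b}$. The fixed locus is homeomorphic to the spectrum of the ring $\pi_0E_{4k+2}^{hQ_8}$ modulo transfers.
\end{maintheorem}

The proof uses Drinfeld's method of level structures \cite{Drinfeld}. Producing the components by isogenies from the locus of the maximal order is modeled on Gross's quasi-canonical liftings \cite{Gross}.

One could still hope that the Dieudonn\'e module gives the correct $Q_8$-module, and hence the correct $E_2$-page. In degree zero, the conjectured answer is a completed local ring of the projective space $\PP(M)$. By describing the true action near the generic points of the $F_b$, we rule this out as well.

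\begin{maintheorem}[Theorem~\ref{thm:H1}]\label{main:H1}
The group $H^1(Q_8;\pi_0E_6)$ has finite length over the Witt vectors. The corresponding group for the completed local ring of $\PP(M)$, at any closed fixed point, has infinite length.
\end{maintheorem}

Finally we return to Real bordism. For a cyclic $2$-group $G$, the underlying homotopy of $N_{C_2}^G\MUR$ is a symmetric algebra, and the Gap Theorem gives $\pi^G_{r\rho-s}N_{C_2}^G\MUR=0$ for all $r$ and $s=1,2,3$ \cite{HHR}. The truncations $BP^{(\!(G)\!)}\langle m\rangle$ provide the models of \cite{BHSZ}. None of these three facts carries over to $Q_8$.

\begin{maintheorem}[Propositions~\ref{prop:nogenerators} and \ref{prop:notruncation}, Theorem~\ref{thm:gap}]\label{main:bordism}
Let $X=N_{C_2}^{Q_8}\MUR$.
\begin{enumerate}
\item If a localization $D^{-1}X$ orients $E_{4k+2}$ equivariantly for some $k\geq 1$, then $\pi_*^eD^{-1}X$ is not a localization of the symmetric algebra of any representation.
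\item For $m\geq2$, the $C_4$-action on $\pi_*^eBP^{(\!(C_4)\!)}\langle m\rangle$ and its formal group does not extend to $Q_8$, even after extending the residue field.
\item The Gap Theorem fails: $\pi^{Q_8}_{\rho-1}X\neq0$.
\end{enumerate}
\end{maintheorem}

For part (3) we identify every slice of $X$, apart from its $Q_8$-geometric fixed points, in terms of the lattices $\pi_{2n}^eX$ (Proposition~\ref{prop:slices}). This is less than a full Slice Theorem. We do not determine those geometric fixed points, and we decompose the lattices only for $n\leq2$. We also do not know whether the classes in part (3) are nonzero in any $E_h$.

\subsection*{Conventions}
\begin{itemize}
\item The prime is $2$. We set $Q=Q_8=\langle i,j\rangle$, with center $Z=\{\pm1\}$ and quotient $V=Q/Z$. Its real regular representation is $\rho$, and $\mathbb{H}$ is its representation on the quaternions.
\item We set $\kappa=\overline{\F}_2$ and $W=W(\kappa)$. Formal groups are one-dimensional and commutative. In an action of $Q$ on a formal or $2$-divisible group, $-1$ is required to act by inversion.
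\item We fix a formal group $\Gamma$ over $\kappa$ of height $h=4k+2$ with a $Q$-action. Its Lubin--Tate spectrum is $E$, and $R=\pi_0E=W[\![u_1,\dots,u_{h-1}]\!]$. The center $Z$ acts trivially on $R$. A linearization over a finite field would give one over $\kappa$ by base change, so our negative results also hold over finite fields.
\end{itemize}

\section{The Quaternionic Fixed Locus}

We first describe the deformations on which the maximal order acts, and then obtain all other fixed points from these by isogeny.

\begin{definition}
If a finite group $G$ acts on a commutative ring $B$, let
\[
  \Fix_G(B)=\Spec B/(2,\ gb-b: g\in G,\ b\in B).
\]
We write $F=\Fix_Q(R)$.
\end{definition}

Let $S$ be a complete noetherian local $\kappa$-algebra with residue field $\kappa$. By \cite{LT}, the map classifying a deformation of $\Gamma$ to $S$ factors through $\Fix_G(R)$ exactly when every element of $G$ lifts to the deformation. Such lifts are unique. For $G=Q$, the equation $2=0$ is automatic, because $-1$ is a commutator and so acts trivially on the Lie algebra.

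We regard a deformation as a $2$-divisible group over $\Spec S$. At a geometric point it is canonically the product of a formal group and an \'etale group $T\otimes\QQ_2/\Z_2$. We call $T$ the \emph{Tate module} of the point, and the height of the formal factor the \emph{height} of the point.

An action of $Q$ is the same as an action of $\Lambda=\Z_2\{1,i,j,ij\}$. In the division algebra $\Lambda\otimes\QQ$, put
\[
  \omega=\tfrac12(-1+i+j+ij),\qquad \Pi=i-j .
\]
Then $\omega^2+\omega+1=0$, $\Pi^2=-2$, and $\Pi\omega=\omega^2\Pi$. The maximal order is $\Hur=\Lambda[\omega]=\Z_2[\omega]\oplus\Z_2[\omega]\Pi$, and
\[
  \Hur/\Pi\Hur=\F_4,\qquad \Lambda=\Z_2+\Pi\Hur,\qquad Q\subset1+\Pi\Hur .
\]
The endomorphism ring of a formal group of finite height over an algebraically closed field consists of all integral elements of a division algebra. A $Q$-action on such a group therefore extends uniquely to $\Hur$.

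\begin{lemma}\label{lem:height}
Suppose $Q$ acts on a formal group of finite height over an algebraically closed field of characteristic $2$. Let $M$ be its covariant Dieudonn\'e module, and let $\zeta$ be the cube root of unity by which $\omega$ acts on its Lie algebra. Then the height has the form $4c+2$, and the $\zeta$-eigenspace of $\omega$ on $M/\Pi M$ has dimension $c+1$.
\end{lemma}

\begin{proof}
Write $M=M_0\oplus M_1$, where $\omega$ acts by the Teichm\"uller lifts of $\zeta$ and $\zeta^2$ respectively. The Verschiebung $\vv$ and the endomorphism $\Pi$ commute, are injective, and interchange the two summands. Since $M/\vv M$ is the Lie algebra, $\vv M_0=M_1$ and $M_0/\vv M_1$ has length one.

Let $c$ be the length of $M_1/\Pi M_0$. As $\Pi M_1=\Pi\vv M_0=\vv\Pi M_0$, the length of $M_0/\Pi M_1$ is $c+1$. Hence $M/\Pi M$ has length $2c+1$, and $M/2M=M/\Pi^2M$ has length $4c+2$.
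\end{proof}

Let $Y\subset F$ be the fixed locus of the group $\langle Q,\omega\rangle$ of order $24$. It classifies the deformations of $\Gamma$ in characteristic $2$ to which the $\Hur$-action lifts.

\begin{proposition}\label{prop:hurwitz}
The scheme $Y$ is isomorphic to $\Spec\kappa[\![t_1,\dots,t_k]\!]$.
\end{proposition}

\begin{proof}
Let $S'\to S$ be a square-zero extension of Artin local $\kappa$-algebras with residue field $\kappa$, and let $\cG$ be a deformation over $S$ with $\Hur$-action. Give the kernel the trivial divided powers. The value of the Dieudonn\'e crystal of $\cG$ on $S'$ is a free module $\DD=\DD_0\oplus\DD_1$ with $\Hur$-action, lifting $M_0/2\oplus M_1/2$. By Grothendieck--Messing theory \cite[Chapter V]{Messing}, lifts of $\cG$ with its action correspond to $\Hur$-equivariant free rank one quotients of $\DD$ lifting $\Lie\cG$.

On such a quotient $\omega$ acts by $\zeta$, and then $\Pi\omega=\omega^2\Pi$ forces $\Pi$ to act by zero. So these quotients are exactly the free rank one quotients of $\DD_0/\Pi\DD_1$ lifting $\Lie\cG$.

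Since $\Pi^2=-2=0$ on $\DD$, we have a periodic complex of free modules
\[
  \cdots\xrightarrow{\Pi}\DD_0\xrightarrow{\Pi}\DD_1\xrightarrow{\Pi}\DD_0\xrightarrow{\Pi}\cdots .
\]
It is exact over the residue field, because $\Pi$ is injective on $M$. It is therefore split exact, and $\DD_0/\Pi\DD_1$ is free. Its rank is $k+1$ by Lemma~\ref{lem:height}. Thus lifts always exist, and the tangent space of $Y$ has dimension $k$.
\end{proof}

Let $\cG$ be the universal group over $Y$, with a coordinate $x$. The kernel $\cG[\Pi]$ is a finite flat $\F_4$-vector space scheme of order $2\cdot4^k$. It is cut out by the Weierstrass polynomial $w(x)$ of the series $[\Pi](x)$. Let $\widetilde Y$ be the closed subscheme of $\cG[\Pi]^k$ classifying the $\F_4$-linear maps $\phi\colon\F_4^k\to\cG[\Pi]$ for which
\begin{equation}\label{eq:level}
  w(x)=\prod_{a\in\F_4^k}\bigl(x-x(\phi(a))\bigr)^2 .
\end{equation}
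Over an algebraically closed field, $\cG[\Pi]$ has $4^e$ points for some $e\leq k$, all of the same multiplicity. There, \eqref{eq:level} holds if and only if $\phi$ is surjective on points.

\begin{proposition}\label{prop:level}
We have $\widetilde Y=\Spec\kappa[\![x_1,\dots,x_k]\!]$, where $x_r=x(\phi(e_r))$. At its generic point, $\phi$ is bijective on points, the Tate module is $\Hur^k$, and the height is $2$.
\end{proposition}

\begin{proof}
The map $\widetilde Y\to Y$ is finite and surjective, with one point over the closed point. So $\widetilde Y$ is the spectrum of a complete local ring of dimension $k$, whose maximal ideal is generated by the $u_n$ and the $x_r$.

Modulo the $x_r$, equation \eqref{eq:level} says that $[\Pi](x)$ is divisible by $x^{2^{h/2}}$. Then $[2](x)$ is divisible by $x^{2^h}$, and so all the $u_n$ vanish. Hence the $k$ elements $x_r$ generate the maximal ideal, which proves the first claim.

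In particular the $x_r$ are nonzero. Using the action of $GL_k(\F_4)$ on $\widetilde Y$, we see that $x(\phi(a))\neq0$ for every $a\neq0$. So $\phi$ is injective at the generic point. The Tate module $T$ there is a free $\Hur$-module with $\Pi^{-1}T/T\cong\F_4^k$. It has rank $4k$ over $\Z_2$, which leaves height $2$ for the formal part.
\end{proof}

We can now construct the components. For $b\geq0$, let $\Gamma_b$ be the base change of $\Gamma$, with its $Q$-action, along the inverse of the $b$-th power of the Frobenius of $\kappa$. Then $x\mapsto x^{2^b}$ is an equivariant isogeny $\Gamma_b\to\Gamma$. Let $Y_b$, $\widetilde Y_b$, and $\cG_b$ be the objects above, formed for $\Gamma_b$.

For $b\leq k$, let $\F_2^b\subset\F_4^k$ be the additive span of $e_1,\dots,e_b$. Over $\widetilde Y_b$, let $C_b\subset\cG_b[\Pi]$ be the divisor with equation
\[
  \prod_{a\in\F_2^b}\bigl(x-x(\phi(a))\bigr)=0 .
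\]
It is finite flat over a domain and is generically a subgroup, so it is a subgroup. It is $Q$-stable, since $Q$ acts trivially on $\cG_b[\Pi]$. Its special fiber is the kernel of $\Gamma_b\to\Gamma$. Thus $\cG_b/C_b$ is a deformation of $\Gamma$ with $Q$-action, classified by a map
\[
  f_b\colon\widetilde Y_b\longrightarrow F .
\]

\begin{theorem}\label{thm:components}
The maps $f_0,\dots,f_k$ are finite. Their images $F_0,\dots,F_k$ are distinct, have dimension $k$, and are all of the irreducible components of $F$. The generic point of $F_b$ has height $2$ and Tate module $\Lambda^b\oplus\Hur^{k-b}$.
\end{theorem}

\begin{proof}
Isogenies preserve height. A point of $\widetilde Y_b$ lying over the closed point of $F$ therefore has height $h$. There $\phi=0$, so it is the closed point. Since both rings are complete with residue field $\kappa$, the map $f_b$ is finite. Hence $F_b$ is closed and irreducible of dimension $k$.

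Let $T'\subset T$ be the generic Tate modules of $\cG_b$ and $\cG_b/C_b$. Choose an $\Hur$-basis of $\Pi^{-1}T'$ lifting the $\phi(e_r)$. In this basis,
\[
  T=(\Z_2+\Pi\Hur)^b\oplus(\Pi\Hur)^{k-b}\cong\Lambda^b\oplus\Hur^{k-b}.
\]
The index of $T$ in $\Hur T$ is $2^b$, so the $F_b$ are distinct.

It remains to show that they cover $F$. The punctured spectrum of a noetherian local ring is Jacobson, so it is enough to treat a point of $F$ with one-dimensional closure. The normalization of this closure is $\Spec S$ with $S\cong\kappa[\![s]\!]$. Let $\cG$ be the resulting deformation over $S$, let $K$ be an algebraic closure of the fraction field, and let $T$ be the Tate module over $K$. Let $T'$ be the largest $\Hur$-submodule of $T\otimes\QQ$ contained in $T$. Since $\Pi\Hur\subset\Lambda$, we have
\[
  2T\subset\Pi\Hur T\subset T'\subset T .
\]

The subgroup $\frac12T'/T$ of $\cG[2](K)$ is stable under $Q$ and under the Galois group. It defines an open and closed subgroup of the generic fiber of $\cG[2]$. Let $C\subset\cG[2]$ be the flat closure of this subgroup, and put $\cG'=\cG/C$. Multiplication by $2$ induces an equivariant isogeny $\psi\colon\cG'\to\cG$. It identifies the Tate module of $\cG'$ with $T'$. Its kernel $\cG[2]/C$ is generically \'etale, with group of points $U=T/T'$.

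Over $K$, the action of $\Lambda$ extends to $\Hur$ on both the formal and the \'etale factor of $\cG'$. So the element $2\omega\in\Lambda$ kills $\cG'[2]$ over $K$, and by flatness also over $S$. Therefore $2\omega$ is divisible by $2$ in $\End(\cG')$, and $\Hur$ acts on $\cG'$.

Write $|U|=2^b$. The special fiber of $\psi$ is an isogeny of formal groups of degree $2^b$, so it is the $b$-fold Frobenius followed by an isomorphism. This identifies the special fiber of $\cG'$ equivariantly with $\Gamma_b$. Hence $\cG'$ defines an $S$-point of $Y_b$.

Now $U$ is a subgroup of $\cG'[\Pi](K)=\Pi^{-1}T'/T'$, and it contains no $\F_4$-line by the maximality of $T'$. If $u\in U\cap\omega U$, then $U$ contains $u$ and $\omega^2u$, hence all of $\F_4u$. So $U\cap\omega U=0$, and an $\F_2$-basis of $U$ is linearly independent over $\F_4$. It follows that $b\leq k$, and that some surjection $\phi\colon\F_4^k\to\cG'[\Pi](K)$ carries $\F_2^b$ isomorphically onto $U$.

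Since $\widetilde Y_b\to Y_b$ is finite, $\phi$ defines an $S$-point of $\widetilde Y_b$ after a finite extension of $S$. The flat subgroups $C_b$ and $\ker\psi$ of $\cG'$ agree generically, so they are equal. Thus $\cG\cong\cG'/C_b$ as deformations of $\Gamma$, and our point lies on $F_b$.
\end{proof}

\subsection{Comparison to Linear Actions and Geometric Fixed Points}

\begin{definition}\label{def:linear}
Let $G$ be a finite $2$-group, let $N$ be a finite-dimensional evenly graded $\kappa[G]$-module, and let $\Delta\in\Sym(N)$ be a homogeneous invariant such that $B=\Sym(N)[\Delta^{-1}]$ has a unit of degree $2$. An action of $G$ on $\pi_*E_h$ is \emph{linearizable} if, for some such $B$, the ring $\pi_0E_h/2$ is equivariantly isomorphic to the completion of $B_0$ at an invariant maximal ideal.
\end{definition}

This includes linear actions on a power series ring in degree zero: add a trivial summand in degree $2$ and invert it.

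\begin{remark}\label{rem:cyclic}
Let $G=C_{2^n}$ with generator $\gamma$, and let $h=2^{n-1}m$. By \cite[Theorem 1.5]{BHSZ}, the ring $\pi_*E_h$ is a completion of
\[
  W[G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot u][(G\cdot u)^{-1}],\qquad |t_r|=2(2^r-1),\quad |u|=2 .
\]
Here $G\cdot t$ denotes $2^{n-1}$ variables $\gamma^st$, and $\gamma^{2^{n-1}}t=-t$. That theorem concerns one particular action, but it covers all of them. Indeed, by Skolem--Noether, any two automorphisms of order $2^n$ are intertwined by an isogeny, and an isogeny is a power of Frobenius followed by an isomorphism. So any two actions agree up to an automorphism of $\kappa$. The same argument applies to actions of $Q$.
\end{remark}

\begin{theorem}\label{thm:nonlinear}
A finite $2$-group of automorphisms of a formal group of height $h$ over $\kappa$ acts linearizably on $\pi_*E_h$ if and only if it is cyclic or $h=2$.
\end{theorem}

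\begin{proof}
By \cite{Hewett} the group is cyclic or $Q$. The cyclic case is Remark~\ref{rem:cyclic}, and the case of $Q$ at height $2$ is in the appendix of \cite{Beaudry}. By Theorem~\ref{thm:components}, it remains to show that the fixed locus of a linearizable action is irreducible.

Write $B=B_0[u^{\pm1}]$ as in Definition~\ref{def:linear}. The ring of functions on $\Fix_G(B)$ is $\Sym(N_G)[\Delta^{-1}]$, which is regular. It also equals $B_0'[u^{\pm1}]$, where $\Spec B_0'$ is cut out of $\Fix_G(B_0)$ by the functions $gu/u-1$. So $B_0'$ is regular.

On $\Fix_G(B_0)$ the map $g\mapsto gu/u$ is a homomorphism, so $(gu/u-1)^{|G|}=0$ there. After completing at a maximal ideal, the fixed locus is thus a nilpotent thickening of the spectrum of a regular local ring. It is therefore irreducible.
\end{proof}

\begin{remark}
For the Dieudonn\'e module, even the dimension is wrong. The fixed locus of $Q$ on $\PP(M/2)$ is $\PP(M/\Pi M)$, of dimension $2k$, whereas $F$ has dimension $k$.
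\end{remark}

We next show that $F$ is visible in homotopy.

\begin{lemma}\label{lem:transfers}
Let $V$ act on a commutative ring $B$. As a subset of $\Spec B$, the fixed locus $\Fix_V(B)$ is the common zero locus of all transfers from proper subgroups of $V$.
\end{lemma}

\begin{proof}
On the fixed locus, $\tr_H^V(b)=[V:H]\,b=0$. Conversely, $2$ is a transfer of $1$. For $b\in B$, let $\sigma_1,\dots,\sigma_4$ be the elementary symmetric functions of the four elements $g(b^2)$, $g\in V$. Then $\sigma_1$ and $\sigma_3$ are transfers of squares from the trivial subgroup, and
\[
  \sigma_2=\sum_{g\neq1}\tr_{\langle g\rangle}^V\bigl(b^2\cdot g(b^2)\bigr).
\]
At a prime containing $2,\sigma_1,\sigma_2,\sigma_3$, all the $g(b^2)$ are roots of $x^4+\sigma_4$. They are therefore equal in the residue field, and so are all the $gb$.
\end{proof}

Regard $E$ as a cofree commutative $Q$-ring spectrum, so that $\ul\pi_0E$ is a Tambara functor. Its geometric fixed points $\Phi^Q\ul\pi_0E$ are the quotient of $\pi_0E^{hQ}$ by all transfers from proper subgroups.

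\begin{corollary}\label{cor:zeroslice}
The natural map $F\to\Spec\Phi^Q\ul\pi_0E$ is a homeomorphism. In particular, this ring has Krull dimension $k$ and exactly $k+1$ minimal primes.
\end{corollary}

\begin{proof}
For $b\in R$, the elements $b^2$, $b^2\cdot g(b^2)$, and $\sigma_4$ underlie the norms of $b$ to subgroups of $Q$ of order $2$, $4$, and $8$. So all the $\sigma_n$ lift to $\pi_0E^{hQ}$, and $2,\sigma_1,\sigma_2,\sigma_3$ lift to the transfer ideal. In particular $\pi_0E^{hQ}\to R$ is integral. Its kernel is nil, by the horizontal vanishing line in the homotopy fixed point spectral sequence \cite{DLS}.

Hence $\Spec R\to\Spec\pi_0E^{hQ}$ is closed and surjective. By the proof of Lemma~\ref{lem:transfers}, the preimage of $\Spec\Phi^Q\ul\pi_0E$ is $F$. The map is injective on $F$, because $b^8=\sigma_4$ there.
\end{proof}

\section{Cohomology at Height Six}

If $Z$ acts trivially on a torsion-free $Q$-module, then inflation identifies its $H^1$ over $V$ with its $H^1$ over $Q$. We therefore work with $V$. We treat the linear model first.

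Let $J\subset\Z[V]$ be the augmentation ideal. The two primitive idempotents of $\Z_2[\omega]\otimes W$ split the left module $\Hur\otimes W$ as $L\oplus L'$, with both summands of rank two. In each, let $y$ be the idempotent and put $x=\Pi y$. Modulo $2$,
\begin{equation}\label{eq:Lmod2}
  gx=x,\qquad gy=y+\lambda(g)x,
\end{equation}
for a homomorphism $\lambda\colon V\to\F_4\subset\kappa$. This homomorphism is bijective, because $g-1$ is a uniformizer of $\Hur$ for $g\in Q\setminus Z$. Passing from $L$ to $L'$ replaces $\lambda$ by $\lambda^2$.

\begin{lemma}\label{lem:lattices}
The following hold, and they also hold with $L$ and $L'$ interchanged.
\begin{enumerate}
\item Every $\Hur\otimes W$-lattice is a sum of copies of $L$ and $L'$.
\item $L\otimes L'\cong W[V]$.
\item $\Sym^2L\cong J\otimes W$.
\item There is an invariant $\Delta\in\Sym^4L$ such that $\Sym L\cong W[\Delta]\otimes(\Sym L)/(\Delta)$ as graded $W[Q]$-modules.
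\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a lattice $M$, lift a basis of $\omega$-eigenvectors of $M/\Pi M$ to eigenvectors in $M$. The resulting map from a sum of copies of $L$ and $L'$ is onto by Nakayama's lemma, and the ranks agree.

(2) Modulo $2$, we have $\sum_{g\in V}g(y\otimes y')=\sum_g\lambda(g)^3\,x\otimes x'=x\otimes x'\neq0$. So $y\otimes y'$ generates a free $\kappa[V]$-module, which has the full dimension $4$.

(3) If $\alpha xy+\beta y^2$ is invariant modulo $2$, then $\alpha\lambda+\beta\lambda^2=0$ for all $\lambda\in\F_4$, so $\alpha=\beta=0$. The invariants of $\Sym^2L/2$ are thus spanned by $x^2$, and so the dual of $\Sym^2L$ is cyclic. Rationally, $\Sym^2L$ is the sum of the three nontrivial characters of $V$. Its dual is therefore $W[V]/(\sum_g g)$, which is the dual of $J\otimes W$.

(4) Take $\Delta=y\cdot iy\cdot jy\cdot ijy$. By \eqref{eq:Lmod2}, its zero locus in $\PP^1_W$ consists of four disjoint sections, permuted simply transitively by $V$. For $n\geq0$, the cokernel of $\Delta\colon\Sym^nL\to\Sym^{n+4}L$ is the module of sections of $\cO(n+4)$ on this locus, so it is induced from $Z$. It is therefore free over the quotient of $W[Q]$ in which the central involution equals $(-1)^n$. Hence each of these maps is split injective.
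\end{proof}

The next statement applies to the Dieudonn\'e module of $\Gamma$ when $h=6$, and equally to its dual.

\begin{proposition}\label{prop:linearH1}
Let $M$ be an $\Hur\otimes W$-lattice of rank $6$ over $W$. Let $R^{\mathrm{lin}}$ be the completed local ring of $\PP(M)=\Proj\Sym(M)$ at a closed fixed point. Then $H^1(V;R^{\mathrm{lin}})$ has infinite length over $W$.
\end{proposition}

\begin{proof}
Write $M=L_1\oplus L_2\oplus L_3$ as in Lemma~\ref{lem:lattices}(1), numbered so that $L_1\cong L_2$. Put $B=\bigoplus_n\Sym^{4n}M$. Then $H^1(V;B)$ is a finitely generated graded $B^V$-module, and it defines a coherent sheaf $\mathcal H$ on $\PP(M)/V$. By flat base change, $H^1(V;R^{\mathrm{lin}})$ is the completed stalk of $\mathcal H$ at the image of the given point.

Let $g\in Q$ have order $4$. The elements $y_r$ and $gy_r$ form a basis of $M$, and $g$ permutes the monomials in this basis up to sign. A monomial of degree $4n$ that is fixed up to sign is a product of $2n$ factors $y_r\cdot gy_r$. Each factor changes sign under $g$, so the monomial is fixed. Thus $B$ is a permutation module over each proper subgroup of $V$, and these subgroups have no $H^1$ with coefficients in $B$. It follows that transfers annihilate $H^1(V;B)$. By Lemma~\ref{lem:transfers}, the support of $\mathcal H$ lies in the image of the fixed plane $\PP(M/\Pi M)\cong\PP^2_\kappa$.

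The lattice $L_1$ is self-dual, since its determinant is trivial. By Lemma~\ref{lem:lattices}(3),
\[
  H^1(V;L_1\otimes L_2\otimes\Sym^2L_3)\cong H^1(V;\End(L_1)\otimes J)\cong\widehat H^0(V;\End(L_1)).
\]
This group is nonzero: the identity has trace $2$, while a transfer from the trivial subgroup has trace divisible by $4$. By Lemma~\ref{lem:lattices}(4), the module $\Sym^{4n}M$ has one summand $L_1\otimes L_2\otimes\Sym^2L_3$ for each monomial of degree $n-1$ in $\Delta_1,\Delta_2,\Delta_3$. So the length of $H^1(V;\Sym^{4n}M)$ grows at least quadratically in $n$.

The support of $\mathcal H$ therefore has dimension at least two, and it is the image of the whole fixed plane. In particular, the completed stalk has infinite length.
\end{proof}

We now turn to $R$ itself. Let $y\colon R\to K$ be a geometric point of characteristic $2$. The $u_n$ form a $2$-basis of $R/2$, so $W[u_1,\dots,u_{h-1}]\to R$ is formally \'etale modulo every power of $2$. A $W$-algebra lift of $y$ to an Artin local $W(K)$-algebra with residue field $K$ is thus the same as a choice of lifts of the $y(u_n)$. These lifts are prorepresented by a power series ring $R\langle y\rangle$ in $h-1$ variables over $W(K)$. It receives a map from $R$, and the stabilizer of $y$ acts on it.

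The pullback of the universal group to $R\langle y\rangle$ is a universal deformation of its fiber at $y$. Indeed, the deformation space of that fiber is formally smooth of relative dimension $h-1$ \cite[4.8]{Illusie}. The Kodaira--Spencer map is a map of free $R/2$-modules of rank $h-1$. It is an isomorphism at the closed point, and hence at $y$.

\begin{proposition}\label{prop:local}
Let $y$ be a geometric generic point of $F_b$. Let $\widehat\cG$ be the universal deformation of the height $2$ formal group at $y$, defined over $R_2=W(K)[\![u_1]\!]$. There are $z_1,\dots,z_k\in R\langle y\rangle$ whose $4k$ translates under $V$ form a regular sequence. For the filtration by powers of the ideal they generate,
\[
  \operatorname{gr}R\langle y\rangle\cong\cO\bigl(\widehat\cG[2]^{k-b}\bigr)[V\cdot z_1,\dots,V\cdot z_k]
\]
as rings with $V$-action, where $V$ permutes the variables.
\end{proposition}

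\begin{proof}
Let $T=\Lambda^b\oplus\Hur^{k-b}$ be the Tate module at $y$. A deformation of the fiber at $y$ is an extension of $T\otimes\QQ_2/\Z_2$ by a deformation of the formal part. Such extensions are classified by homomorphisms from $T$ to the formal group, as for Serre--Tate coordinates. So $\Spf R\langle y\rangle$ is the formal scheme $\Hom(T,\widehat\cG)$ over $\Spf R_2$, with $Q$ acting through both $T$ and $\widehat\cG$.

Let $T_0=\Lambda^k\subset T$, with $\Lambda$-basis $e_1,\dots,e_k$. Let $z_r$ send a homomorphism $q$ to the coordinate of $q(e_r)$. The four translates of $z_r$ are coordinates of $q(e_r)$, $q(ie_r)$, $q(je_r)$, and $q(ije_r)$. So the ring of functions on $\Hom(T_0,\widehat\cG)$ is $R_2[\![V\cdot z_1,\dots,V\cdot z_k]\!]$.

The quotient $T/T_0$ is $(\Z/2)^{k-b}$ with trivial action. Hence the restriction $\Hom(T,\widehat\cG)\to\Hom(T_0,\widehat\cG)$ is finite flat, with kernel $\widehat\cG[2]^{k-b}$. Both claims follow.
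\end{proof}

\begin{lemma}\label{lem:heighttwo}
For every subgroup $H\leq V$, both $H^1(H;R_2)$ and $H^1(H;\cO(\widehat\cG[2]))$ vanish.
\end{lemma}

\begin{proof}
For a module $B$ without $2$-torsion, $H^1(H;B)$ vanishes if and only if $B^H\to(B/2)^H$ is onto.

The group $V$ acts faithfully on $R_2/2=K[\![u_1]\!]$. Otherwise a square root of $-1$ would act on the formal part of the generic fiber, which has height one and endomorphism ring $\Z_2$. Hence $K[\![u_1]\!]^H$ is the power series ring on the norm of $u_1$. Norms lift to invariants, so $H^1(H;R_2)=0$.

Put $B=R_2[\![x]\!]/([2](x)/x)$. The kernel of $\cO(\widehat\cG[2])\to B$ is the annihilator of the augmentation ideal, and the augmentation maps it isomorphically onto $2R_2$. We obtain an equivariant exact sequence
\[
  0\to R_2\to\cO(\widehat\cG[2])\to B\to0 .
\]
Modulo $2$ we have $[2](x)/x=xx'$, where $x'=u_1+\epsilon x^2+\cdots$ for a unit $\epsilon$. Thus $B/2=K[\![x,x']\!]/(xx')$. Its two branches have degrees $1$ and $2$ over $K[\![u_1]\!]$, so $H$ preserves each of them and acts faithfully on it.

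The ring $B/2$ is the fiber product of its branches over $K$. Its invariants are therefore topologically generated by the norms of $x$ and $x'$. These lift to invariants of $B$, so $H^1(H;B)=0$, and the exact sequence finishes the proof.
\end{proof}

\begin{theorem}\label{thm:H1}
If $h=6$, then $H^1(Q;R)$ has finite length over $W$. In particular, $R$ is not isomorphic as a $W[Q]$-module to any of the rings $R^{\mathrm{lin}}$ of Proposition~\ref{prop:linearH1}.
\end{theorem}

\begin{proof}
First let $H<V$ have order two, and apply Remark~\ref{rem:cyclic} to its preimage $\langle\gamma\rangle\cong C_4$. Every variable there has degree $2$ modulo $4$. A Laurent monomial of degree zero that is fixed up to sign is thus a product of an even number of factors $(t\cdot\gamma t)^{\pm1}$, and so it is fixed. The degree zero part is then a permutation module before completion. By flatness of completion,
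\begin{equation}\label{eq:cyclicH1}
  H^1(H;R)=0 .
\end{equation}

Choose invariants $b_1,\dots,b_5\in R^V$ which, together with $2$, form a system of parameters. Then $R$ is finite over $P=W[\![b_1,\dots,b_5]\!]$, and $H^1(V;R)$ is a finitely generated $P$-module killed by $4$. We must show that it vanishes at each nonmaximal prime $\mathfrak q$ of $P$ containing $2$.

Let $p\colon P\to K$ be a geometric point over $\mathfrak q$, and form $P\langle p\rangle$ in the same way as $R\langle y\rangle$. Choose a regular system of parameters $2,c_1,\dots,c_d$ of $P_{\mathfrak q}$. Since $\kappa$ is perfect, the $dc_r$ are linearly independent in $\Omega_{(P/2)/\kappa}\otimes K$, which is the cotangent space of $P\langle p\rangle/2$. So these parameters form a regular sequence in $P\langle p\rangle$, and $P_{\mathfrak q}\to P\langle p\rangle$ is faithfully flat by the local criterion.

The finite $P\langle p\rangle$-algebra $R\otimes_PP\langle p\rangle$ is a product of local rings, indexed by the points $y\colon R\to K$ extending $p$. The factor at $y$ prorepresents the lifts of $y$, so it is $R\langle y\rangle$. Writing $V_y$ for the stabilizer of $y$, Shapiro's lemma gives
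\[
  H^1(V;R)\otimes_PP\langle p\rangle\cong\prod_{\text{orbits}}H^1(V_y;R\langle y\rangle).
\]

If $V_y\neq V$, the factor is a summand of $H^1(V_y;R)\otimes_PP\langle p\rangle$, which vanishes by \eqref{eq:cyclicH1}. If $V_y=V$, then $y$ is a nonclosed point of the curve $F$, so it is a generic point of $F_0$ or $F_1$. By Proposition~\ref{prop:local}, each graded piece of $R\langle y\rangle$ is then a sum of modules $\Z[V/H]\otimes\cO(\widehat\cG[2])$ or $\Z[V/H]\otimes R_2$. These have no $H^1$ by Lemma~\ref{lem:heighttwo}. The filtration is complete, so $H^1(V;R\langle y\rangle)=0$ as well.
\end{proof}

\section{Quaternionic Real Bordism}

Let $X$ be the $2$-localization of $N_{C_2}^Q\MUR$, and write $A=\pi_*^eX$ and $A_n=\pi_{2n}^eX$. As in \cite[Section 11]{HHR}, the ring $A=\pi_*(MU^{\wedge4})_{(2)}$ classifies families of formal group laws $(\Gamma_g)_{g\in Q}$ with a transitive system of strict isomorphisms, in which $\Gamma_g\to\Gamma_{-g}$ is the series $-[-1]_{\Gamma_g}(x)$. The group permutes the indices. So $\Fix_Q(A\otimes\kappa)$ classifies formal group laws over $\kappa$-algebras with a $Q$-action by strict automorphisms.

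\begin{proposition}\label{prop:nogenerators}
Let $D\in A$ be an invariant that is nonzero at some $\kappa$-point of $\Fix_Q(A\otimes\kappa)$ of finite height at least $6$. Then $A[D^{-1}]$ is not equivariantly isomorphic to a localization of the symmetric algebra of a representation.
\end{proposition}

The hypothesis holds for $D=1$, and whenever an equivariant orientation of $E$, with $h\geq6$, sends $D$ to a unit.

\begin{proof}
For a localized symmetric algebra, the ring of functions on the fixed locus over $\kappa$ is a localized polynomial ring. So it suffices to show that $\Fix_Q(A[D^{-1}]\otimes\kappa)$ is reducible.

Let $\alpha$ and $\beta$ be the coefficients of $x^2$ in the series $[i](x)$ and $[j](x)$. We have $(i-1)^2=-2i$, and similarly for $j$. At a geometric point of height greater than $2$, including infinite height, this gives $\alpha=\beta=0$. Height one does not occur, by Lemma~\ref{lem:height}.

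At a point of height $2$, the endomorphisms $i-1$ and $j-1$ have leading terms $\alpha x^2$ and $\beta x^2$. The unit $(j-1)(i-1)^{-1}\in\Hur$ reduces to an element of $\F_4\setminus\F_2$, and $\beta/\alpha$ is the scalar by which it acts on the Lie algebra. So for a primitive cube root of unity $\zeta\in\kappa$, the function
\[
  (\beta-\zeta\alpha)(\beta-\zeta^2\alpha)
\]
vanishes at every point of the fixed locus.

Take $\Gamma$ to be the formal group law at the given point. After lifting its coordinate, the deformations $\cG_0$ and $\cG_1/C_1$ define maps from $\widetilde Y_0$ and $\widetilde Y_1$ to the fixed locus. The actions are strict because these schemes are reduced, and $D$ is a unit on both of them.

Both generic points have height $2$. Since $C_b$ is generically \'etale, $\F_4$ acts on the Lie algebra at the generic point of $\widetilde Y_b$ as it does on $\Lie\Gamma_b$. For $b=0$ and $b=1$ these two embeddings $\F_4\to\kappa$ differ by Frobenius. So $\beta/\alpha$ takes both values $\zeta$ and $\zeta^2$, and neither factor above vanishes identically where $D\neq0$.
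\end{proof}

Recall from \cite{BHSZ} that $\pi_*^eBP^{(\!(C_4)\!)}\langle m\rangle=\Z_{(2)}[C_4\cdot t_1,\dots,C_4\cdot t_m]$, with $|t_r|=2(2^r-1)$. A generator of $C_4$ acts on the formal group law through the strict isomorphism $\psi$ which is the formal sum of $x$ and the $t_rx^{2^r}$.

\begin{proposition}\label{prop:notruncation}
For $m\geq2$, the action of $C_4$ on the graded $\kappa$-algebra $\pi_*^eBP^{(\!(C_4)\!)}\langle m\rangle\otimes\kappa$ and its formal group does not extend to an action of $Q$.
\end{proposition}

\begin{proof}
Suppose that it does. Since $C_4$ is normal, $Q$ acts on the ring $\kappa[t_1,\dots,t_m]$ of functions on the $C_4$-fixed locus. Let $n\geq2$ be the even member of $\{m-1,m\}$. The ideal $(t_1,\dots,t_{n-1})$ is stable for degree reasons, and the quotient is $\kappa[t_n]$ or $\kappa[t_n,t_{n+1}]$. As $2^n-1$ does not divide $2^{n+1}-1$, each generator of the quotient spans its degree. So the $2$-group $Q$ acts trivially on the quotient.

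Thus $Q$ acts on the formal group at the point where $t_n=1$ and the other $t_r$ vanish. There $\psi-1$ has height $n$ and $(\psi-1)^2=-2\psi$, so the formal group has height $2n\equiv0\pmod4$. This contradicts Lemma~\ref{lem:height}.
\end{proof}

\subsection{Slices and the Gap Theorem}

We use the regular slice filtration \cite{Ullman}, with connective covers $P_n$, truncations $P^n$, and slices $P^n_n$. A spectrum is slice $n$-connective if and only if its $H$-geometric fixed points are $\lceil n/|H|\rceil$-connective for all $H$ \cite{HY}.

Let $\cP$ be the family of proper subgroups of $Q$. Every nontrivial subgroup contains $Z$, so we may take $E\cP$ to be a $V$-CW complex. For a $Q$-module $N$, let $N^{\mathrm{fix}}$ and $N^{\mathrm{orb}}$ be the Mackey functors whose values at $Q/H$ are $N^H$ and $N_H$.

\begin{proposition}\label{prop:slices}
The odd slices of $X$ vanish. After smashing with $E\cP_+$, the slice $P^{2n}_{2n}X$ becomes equivalent to
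\[
\begin{cases}
  \Sigma^{r\rho}HA_n^{\mathrm{fix}} & n=4r,\\
  \Sigma^{r\rho-2}HA_n^{\mathrm{fix}} & n=4r-1,\\
  \Sigma^{r\rho-4}HA_n^{\mathrm{orb}} & n=4r-2,\\
  \Sigma^{r\rho+\mathbb H-2}HA_n^{\mathrm{orb}} & n=4r+1 .
\end{cases}
\]
\end{proposition}

\begin{proof}
On each subgroup $C_4\subset Q$, the spectrum $X$ agrees with the restriction of $N_{C_2}^{C_8}\MUR$. By the Slice Theorem \cite[Theorem 6.1]{HHR}, its odd slices vanish there, and its $2n$-slice is a wedge of spectra induced from $S^{l\rho_H}\wedge H\ul\Z_{(2)}$, with $H\neq e$ and $l|H|=2n$. An odd slice of $X$ thus has only $Q$-geometric fixed points. By the criterion of \cite{HY} it is slice connective in the next dimension as well, so it is zero.

Now desuspend $P^{2n}_{2n}X$ by the indicated virtual representation, which is orientable. In the four cases, the summands over $C_4$ are induced from $S^{d-U}\wedge H\ul\Z_{(2)}$, where $d=\dim U$ and $U$ is respectively
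\[
  0;\qquad \sigma;\qquad 2\sigma\ \text{ or }\ \rho_{C_4};\qquad 3\sigma .
\]
Here $\sigma$ is the sign representation of $C_2$. We have $\pi_s^H(S^{d-U}\wedge H\ul\Z)=\widetilde H^{d-s}(S^U/H;\Z)$, and
\[
  S^\sigma/C_2\simeq *,\quad S^{2\sigma}/C_2\cong S^2,\quad S^{\rho_{C_4}}/C_4\simeq\Sigma^2\mathbb{RP}^2,\quad S^{3\sigma}/C_2\simeq\Sigma\mathbb{RP}^2 .
\]
So the homotopy is concentrated in degree zero. In the first two cases it is given by invariants. In the last two, the top cells are free, so the transfer from the trivial subgroup is onto, and it identifies these groups with the coinvariants.

Thus, on proper subgroups, the desuspended slice is an Eilenberg--Mac~Lane spectrum, and the relevant one of the natural maps $A_n^{\mathrm{orb}}\to\ul\pi_0\to A_n^{\mathrm{fix}}$ is an isomorphism.
\end{proof}

We need the first two lattices.

\begin{lemma}\label{lem:A12}
There are isomorphisms of $W[Q]$-modules
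\[
  A_1\otimes W\cong L\oplus L',\qquad A_2\otimes W\cong(J\otimes W)^2\oplus W[V]^2 .
\]
\end{lemma}

\begin{proof}
The second homology of the underlying spectrum of $X$ is induced from the sign representation of $Z$, so its $2$-completion is $\Lambda$. The Hurewicz map embeds $A_1$ with index two, the cokernel being detected by $Sq^2$ on the Thom class. The only submodule of index two in the local ring $\Lambda$ is $\Pi\Hur\cong\Hur$. This gives the first claim.

The ring $A$ is polynomial, and in degree $4$ the Hurewicz map is a $2$-local isomorphism on indecomposables. So $A_2/\Sym^2A_1\cong\Z_{(2)}[V]$, and this free module splits off. Now apply parts (2) and (3) of Lemma~\ref{lem:lattices} to $\Sym^2(L\oplus L')$.
\end{proof}

In particular $A_1$ is not induced from $Z$, as it would be under the formula suggested in \cite[Conjecture C]{GKM}.

For a $V$-module $N$, put $H^\cP_s(N)=H_s(C_*(E\cP)\otimes_{\Z[V]}N)$. These groups have long exact sequences for short exact sequences that split over every proper subgroup. They vanish for $s>0$ on modules induced from proper subgroups. They also form the bottom row of the $E^2$-page of the spectral sequence
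\[
  E^1_{s,t}=H_t(V;C_s(E\cP)\otimes N)\Rightarrow H_{s+t}(V;N).
\]
Hence $H_1(V;N)\to H_1^\cP(N)$ is onto, and $H_*(V;N)\cong H_*^\cP(N)$ if $N$ has no higher homology over proper subgroups.

\begin{lemma}\label{lem:relative}
We have $H_2^\cP(A_1/2)\cong\F_2^2$ and $H_2^\cP(A_2)=0$.
\end{lemma}

\begin{proof}
We may extend scalars to $W$. By \eqref{eq:Lmod2}, the module $L/2$ is free over each subgroup of order two. It has the form $\kappa[V]/(\delta)$ for a presentation $\kappa[V]=\kappa[\delta,\delta']/(\delta^2,\delta'^2)$. The periodic resolution by $\delta$ gives $H_2(V;L/2)=\kappa$. The same holds for $L'$, which proves the first claim.

For the second, it suffices by Lemma~\ref{lem:A12} to show that $H_2^\cP(J)=0$. The oriented chain complex of the tetrahedron with vertex set $V$ gives an exact sequence
\[
  0\to J^*\to C_1\to J\to0,\qquad J^*=C_2/C_3\cong\Z[V]/(\textstyle\sum_g g).
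\]
The module $C_1$ of edges is a sum of modules induced from subgroups of order two. Write $V=\{1,a,b,ab\}$. The edges $\{1,a\}$, $\{1,b\}$, $\{a,ab\}$ form an $a$-invariant spanning tree, so the sequence splits over $\langle a\rangle$. By symmetry it splits over every proper subgroup. Hence $H_2^\cP(J)\cong H_1^\cP(J^*)$. This is a quotient of $H_1(V;J^*)=\ker(4\colon\Z\to\Z)=0$.
\end{proof}

\begin{theorem}\label{thm:gap}
The group $\pi^Q_{\rho-1}X$ is nonzero.
\end{theorem}

\begin{proof}
For a $Q$-spectrum $X'$, let $t(X')=\Phi^QF(E\cP_+,X')$. This is the cofiber of the map $(E\cP_+\wedge X')^Q\to F(E\cP_+,X')^Q$. The functor $t$ is exact and lax symmetric monoidal, and it depends only on $E\cP_+\wedge X'$. It turns suspension by $U$ into suspension by $\dim U^Q$. For a Mackey functor $\ul N$ and $s\geq2$, the group $\pi_st(H\ul N)$ is the Bredon homology $H_{s-1}(E\cP;\ul N)$.

Write $t_n=t(P^n_nX)$. Proposition~\ref{prop:slices} and Lemma~\ref{lem:relative} give
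\begin{equation}\label{eq:tate}
  \pi_1t_2=H_2^\cP(A_1/2)=\F_2^2,\qquad \pi_0t_4=H_2^\cP(A_2)=0,\qquad t_6=0 .
\end{equation}
The first equation uses $(A_1)_Z=A_1/2$. The last holds because $A_3^{\mathrm{fix}}$ vanishes at every subgroup containing $Z$.

Next consider $t_0=t(H\ul\Z_{(2)})$. The ring map $\Phi^VH\ul\Z=\Phi^QH\ul\Z\to t_0$ is an isomorphism on $\pi_2$, since both groups are $H_1(E\cP;\ul\Z)$. By \cite{HK}, the ring $\pi_*\Phi^VH\ul{\F}_2$ is the domain
\[
  \F_2[y_1,y_2,y_3]/(y_1y_2+y_1y_3+y_2y_3),\qquad |y_r|=1 .
\]
It has dimensions $1,3,5$ in degrees $0,1,2$. Since $2=0$ in $\pi_0\Phi^VH\ul\Z$, the Bockstein sequence shows that $\pi_*\Phi^VH\ul\Z$ is a subring with dimensions $1,2,3$ in these degrees. Squaring is injective and additive on it. So $\pi_2t_0$ has dimension three, and it contains a two-dimensional space of squares.

Slice connectivity is additive under smash products, so the covers $P_nX$ form a filtered commutative ring. The connecting map $\partial\colon\pi_2t_0\to\pi_1t_2$ is therefore a differential in a spectral sequence of commutative $\F_2$-algebras. It kills squares, so its rank is at most one. By \eqref{eq:tate} it is not onto, and hence $\pi_1t(P^2X)\neq0$. The other two equations in \eqref{eq:tate} show that $\pi_1t(P^7X)\to\pi_1t(P^2X)$ is onto. Thus
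\[
  \pi_1t(P^7X)\neq0 .
\]

Finally, put $X'=\Sigma^{-\rho}P^7X$. Since $\Sigma^{-\rho}P_8X$ is connective, $\pi_{-1}^QX'=\pi^Q_{\rho-1}X$. The isotropy separation square for $\cP$ gives an exact sequence
\[
  \pi_0\Phi^QX'\oplus\pi_0^QF(E\cP_+,X')\longrightarrow\pi_0t(X')\longrightarrow\pi_{-1}^QX' .
\]
The homotopy Mackey functors of $X'$ lie in negative degrees, so the second summand on the left vanishes. The first summand is $\pi_1\Phi^QP^7X$. Since $\Phi^QP_8X$ is $1$-connective, this is a quotient of $\pi_1\Phi^QX=\pi_1MO=0$. So the nonzero group $\pi_0t(X')=\pi_1t(P^7X)$ injects into $\pi^Q_{\rho-1}X$.
\end{proof}

\end{document}
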